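\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=20mm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\Aff}{\mathrm{Aff}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\dlog}{dlog}

\begin{document}

\title{A presentation of the automorphism group of the polynomial ring\\ in three variables}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
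By Jung and van der Kulk, the automorphism group of the polynomial ring in two variables is an amalgamated free product. In three variables, Umirbaev found defining relations for the tame subgroup, which is a proper subgroup. In this paper, we give defining relations for the whole automorphism group of $\C[x_1,x_2,x_3]$. The group is obtained from a tree of stabilizers by imposing one braid relation and identifying the copies of one transposition. The stabilizers are those of $\C[x_1,x_3]$ and of the algebras $\C[f]$, where the generic fibre of $f$ is a Danielewski surface.
\end{abstract}

\section{Introduction}

Let $B:=\C[x_1,x_2,x_3]$ and $G:=\mathrm{Aut}_{\C}B$. We identify $\phi\in G$ with $(\phi(x_1),\phi(x_2),\phi(x_3))$. Such a triple is a {\it coordinate system}, and its entries are {\it coordinates}. The affine subgroup $\Aff$ and the triangular automorphisms generate the {\it tame subgroup}.

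In two variables, Jung \cite{Jung} found generators of the automorphism group, and van der Kulk \cite{vdK} found its amalgamated product structure. In three variables, Shestakov-Umirbaev \cite{SU} proved in 2004 that Nagata's automorphism is not tame. Umirbaev \cite{Um} then determined the relations of the tame subgroup, and Wright \cite{Wr} expressed it as an amalgam of three groups. The group $G$ also contains the exponentials of the rank three locally nilpotent derivations of Freudenburg \cite{Fr1}, whose wildness was studied by Kuroda \cite{Ku}. In 2020, Yasuda \cite{Ya} showed that one such exponential and $\Aff$ generate an amalgamated free product, and deduced that this exponential is not co-tame.

These results describe subgroups of $G$. Our aim is to find all the relations of $G$ itself. The answer involves the following polynomials, which were studied by Daigle \cite{D1}, \cite{D2}.

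\begin{dfn}
We call $f\in B\setminus\C$ a {\it Danielewski polynomial} if
$$B\otimes_{\C[f]}\C(f)\simeq \C(f)[U,V,T]/(UV-p(T))$$
for some non-constant $p\in\C(f)[T]$. We then set $m(f):=\deg p$, and call $\C[f]$ a {\it Danielewski algebra}.
\end{dfn}

Theorem \ref{main} presents $G$ in terms of the stabilizers of the Danielewski algebras. We derive it from a description of all the cycles in a version of Freudenburg's graph of local slice constructions \cite{Fr1}.

Several ideas come from earlier work. Lamy-Przytycki \cite{LP} studied the tame subgroup through a space of monomial valuations; we use all toric degenerations of $B$ instead. Reading generators and relations from the geography of log models is the method of Hacon-McKernan \cite{HM} and Kaloghiros \cite{Kg} for Sarkisov links. Our wall crossings are mutations in the sense of Ilten \cite{Il}, and their numerical behaviour resembles the Markov descent in Hacking-Prokhorov \cite{HP}. The use of leading terms of locally nilpotent derivations is due to Makar-Limanov. We work over $\C$ because some arguments are topological.

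\section{Main result}

By a {\it kernel} we mean the kernel of a non-zero locally nilpotent derivation of $B$. Let $f$ be a Danielewski polynomial with $m(f)\ge2$. A {\it parent} of $f$ is a Danielewski polynomial $g$ such that $\C[f,g]$ is a kernel and $m(g)$ is as small as possible. We write $G_f$ for the stabilizer of $\C[f]$ in $G$, and $G_{13}$ for that of $\C[x_1,x_3]$. By Kaliman \cite{Ka}, $m(f)=1$ if and only if $f$ is a coordinate.

\begin{pro}\label{parent}
{\rm (i)} If $m(f)\ge2$, then $f$ has a parent $g$, and $\C[g]$ is unique up to $G_f$. By passing to parents repeatedly, we reach a coordinate.

{\rm (ii)} If the parent is a coordinate then, up to $G$, it is $x_1$, and $f$ is a coordinate of $\C[x_1x_3,x_2]$.

{\rm (iii)} A kernel which contains two Danielewski algebras is either a translate of $\C[x_1,x_3]$ under $G$, or equal to $\C[f,g]$ with $g$ a parent of $f$. In the second case, its stabilizer preserves $\C[g]$, and is transitive on its other Danielewski algebras.
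\end{pro}

Hence, we can choose a set $\cD\ni x_1$ of polynomials representing the $G$-orbits of Danielewski algebras, with the following properties. Each $f\in\cD\setminus\{x_1\}$ has a parent $f^-\in\cD$. If $f^-=x_1$, then $f$ is a coordinate of $\C[x_1x_3,x_2]$. Thus $\cD$ is a tree with root $x_1$. Up to $G$, its remaining members arise from those just described by the explicit shears and mutations of Section \ref{slice}. For example, the polynomials
$$f=x_1x_3-x_2^2\quad\text{and}\quad g=x_3f^2+2x_1x_2f+x_1^3$$
used in \cite{Ya} have $m(f)=2$ and $m(g)=3$, and their parents are $x_1$ and $f$.

Set $\tau:=(x_3,x_2,x_1)\in G_{13}$ and $\upsilon:=(x_1,x_3,x_2)\in G_{x_1}$. Here is our main theorem.

\begin{thm}\label{main}
The group $G$ is the quotient of the free product of $G_{13}$ and the groups $G_f$, $f\in\cD$, by the following relations.
\begin{itemize}
\item[\rm (R1)] The two copies of $G_{13}\cap G_{x_1}$ are identified, and so are the two copies of $G_f\cap G_{f^-}$ for each $f\ne x_1$.
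\item[\rm (R2)] If $f^-=x_1$, then $\tau\in G_f$ is identified with $\tau\in G_{13}$.
\item[\rm (R3)] $(\tau\upsilon)^3=1$.
\end{itemize}
\end{thm}

Let $\cG$ be the graph whose vertices are the factorially closed subalgebras $\ne\C$ of $B$ contained in some kernel, and whose edges are the proper inclusions. Each vertex is a kernel or has the form $\C[f]$. Let $(x,y,z)$ be a coordinate system, and $f\notin\C[xz]$ a coordinate of $\C[xz,y]$. Then
$$\C[x],\ \ \C[x,f],\ \ \C[f],\ \ \C[f,z],\ \ \C[z],\ \ \C[z,x]$$
is a cycle of $\cG$, which we call {\it basic}. Theorem \ref{main} rests on the following result.

\begin{thm}\label{key}
The graph $\cG$ is connected, and its fundamental group is normally generated by the basic cycles.
\end{thm}

We first deduce Theorem \ref{main} from Proposition \ref{parent} and Theorem \ref{key}.

\begin{proof}[Proof of Theorem \ref{main}]
A vertex $\C[f]$ which is not Danielewski is a leaf, by (F3) below. Delete these vertices, and then the kernels which have become leaves. By Proposition \ref{parent}, a fundamental domain for $G$ in the remaining graph is the tree with vertices $\C[x_1,x_3]$, $\C[f]$ and $\C[f,f^-]$. The stabilizer of $\C[f,f^-]$ lies in $G_{f^-}$. Hence, the amalgam $\tilde G$ of the stabilizers along this tree is the group defined by (R1). By Bass-Serre theory \cite{Se}, $\tilde G\to G$ is surjective with kernel $\pi_1(\cG)$.

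Consider a basic cycle. If $m(f)=1$, then $(x,f,z)$ is a coordinate system. The cycle is then a translate of the orbit of the edge $\C[x_1]\subset\C[x_1,x_3]$ under $\langle\tau,\upsilon\rangle$, and gives (R3). If $m(f)\ge2$, then by Lemma \ref{standard} we may assume that $(x,z)=(x_1,x_3)$ and $f\in\cD$. The cycle is the union of the path from $\C[f]$ to $\C[x_1,x_3]$ in the fundamental domain and its image under $\tau$. It gives (R2).
\end{proof}

We record two corollaries. The first is the analogue for $G$ of Wright's theorem.

\begin{cor}
The group $G$ is the amalgamated product of $\Aff$, $G_{13}$ and the groups $G_f$, $f\in\cD$, along their pairwise intersections.
\end{cor}
\begin{proof}
Relations (R1)--(R3) hold in this product, so its natural map to $G$ has a homomorphic section. The section is surjective, since $\Aff\cap G_{13}$ and $\Aff\cap G_{x_1}$ generate $\Aff$.
\end{proof}

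\begin{cor}
Take $f\in\cD\setminus\{x_1\}$. Let $G^+$ be generated by the $G_h$ for $h=f$ and the descendants $h$ of $f$, and $G^-$ by $G_{13}$ and the other $G_h$. Set $E:=\langle G_f\cap G_{x_1},\tau\rangle$ if $f^-=x_1$, and $E:=G_f\cap G_{f^-}$ otherwise. Then $G=G^-*_EG^+$. In particular, $G_f\cap\langle\Aff,G_{x_1}\rangle\subset E$.
\end{cor}
\begin{proof}
Two homomorphisms on $G^-$ and $G^+$ which agree on $E$ respect (R1)--(R3), and so extend to $G$.
\end{proof}

\section{Local slice constructions}\label{slice}

Set $X:=\Spec B$ and $\omega:=dx_1\wedge dx_2\wedge dx_3$. We use the following known facts; see \cite[Chapter 5]{Fr2} and \cite{DK} for (F1), and \cite{D1}, \cite{D2} for (F2) and (F3).

(F1) A kernel $A$ is factorially closed, and has the form $\C[f,g]$. The Jacobian derivation $\Delta=\Delta_{(f,g)}$ is locally nilpotent with kernel $A$. The ideal $A\cap\Delta(B)$ is principal. We call its generator the {\it plinth} of $A$.

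(F2) Let $K$ be a field of characteristic zero. A {\it frame} of a $K$-algebra is a system of generators $(g,r,g^*)$ with the single relation $gg^*=p(r)$, where $p$ is monic of degree $m\ge1$. Assume that $m\ge2$. Then any two frames are connected by rescalings, substitutions $r\mapsto r+\psi(g)$, and exchanges of $g$ and $g^*$. The kernels of the non-zero locally nilpotent derivations are the algebras $K[g]$. In particular, suppose that two frames are connected by $\epsilon$ exchanges, and that their polynomials have no term of degree $m-1$. Then, for some $c\in K^*$,
\begin{equation}\label{frames}
p_1(T)=c^mp(T/c),\qquad \dlog g_1\wedge dr_1=(-1)^\epsilon c\,\dlog g\wedge dr .
\end{equation}

(F3) Two distinct kernels meet in $\C$ or in a Danielewski algebra. A Danielewski polynomial lies in at least two kernels, and is a coordinate of each kernel containing it. For a kernel $\C[f,g]$, the polynomial $f$ is Danielewski if and only if the plinth has degree at most one in $g$, and the degree is zero if and only if $m(f)=1$. If $\Delta(r)\in\C(f)^*g$, then $(g,r)$ extends to a frame over $\C(f)$.

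We also need a remark on residues. Let $A$ be a kernel, and $0\ne\pi\in A\cap\Delta(B)$. The prime factors of $\pi$ define irreducible surfaces $E_i\subset X$. Let $\xi_i$ be classes in $H^1(\,\cdot\,,\Z)$ of Zariski open subsets of the $E_i$, whose residues add up to the zero $1$-cycle on $X$. Since $X$ is acyclic, the Gysin sequence shows that the $\xi_i$ are the residues of a class in $H^2(\Spec B[1/\pi],\Z)$. Since $B[1/\pi]$ is a polynomial ring over $A[1/\pi]$, we get:

(F4) The $\xi_i$ are the pull-backs of the residues of a class in $H^2(\Spec A[1/\pi],\Z)$.

\begin{lemm}\label{comb}
If $m(f)\ge2$, then each kernel containing $f$ has the form $\C[f,g]$ with plinth $g\,a(f)$.
\end{lemm}
\begin{proof}
The plinth has exactly one prime factor $a_1(f)g+a_0(f)$ outside $\C[f]$. By (F2), the normalization of the corresponding surface maps onto a smooth affine curve $C$ with function field $\C(f)[T]/(p)$, and the general fibres are lines. Suppose that $a_1(\lambda)=0$. Then $C$ has punctures $P$ and $P'$ over $f=\lambda$ and $f=\infty$. Take a class in $H^1(C,\Z)$ with residues $1$ at $P$, $-1$ at $P'$ and $0$ elsewhere. By (F4), it comes from an open subset of the $f$-line. Hence, $P$ is unramified and is the only point over $\lambda$. This contradicts $m(f)\ge2$. So $a_1$ is a constant.
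\end{proof}

Suppose that a kernel contains two Danielewski algebras $\C[f]$ and $\C[f']$. Its plinth is $a(f)$ or $g\,a(f)$. By (F3), it has degree at most one on a general line $f'=\text{const}$, so $\deg a\le1$. Thus, in suitable coordinates of the kernel, one of the following holds.

(a) The plinth is $1$, and the kernel is a translate of $\C[x_1,x_3]$.

(b) The plinth is $g$, and the Danielewski algebras in the kernel are $\C[g]$ and the $\C[f+h(g)]$.

(c) The plinth is $fg$, and the Danielewski algebras in the kernel are $\C[f]$ and $\C[g]$.

\begin{dfn}
We call $(f,g,r)\in B^3$ a {\it triple} if $\C[f,g]$ is a kernel and $\Delta_{(f,g)}(r)\in\C^*fg$. Then $\omega$ is a constant multiple of $\dlog f\wedge\dlog g\wedge dr$. We set $m:=m(f)$ and $n:=m(g)$, and write the relations of the frames over $\C(f)$ and $\C(g)$ as
$$gg^*=p(f,r),\qquad ff^*=q(g,r).$$
\end{dfn}

\begin{lemm}\label{triple}
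We have $p\in\C[f,r]$, and the curve $p=0$ has a birational polynomial parametrization $(f(s),r(s))$. The algebra $B':=\C[f,g,r,g^*]$ lies in $B$, and $B'[1/f]=B[1/f]$. The same holds for $q$. After adding a constant to $r$, we have $p(0,r)=r^m$ and $q(0,r)=r^n$.
\end{lemm}
\begin{proof}
The normalized surfaces $g=0$ and $f=0$ map onto smooth affine curves $C_p$ and $C_q$, as in the previous proof. Apply (F4) with $\pi=fg$. A pair of classes on these curves whose residues cancel on $X$ is a multiple of $(\dlog f,-\dlog g)$. Taking pairs $(\xi,0)$, we get $H^1(C_p,\Z)=0$. Hence $C_p$ is a line, and so is $C_q$. This gives the parametrizations, and $g^*\in B$.

We may assume that $r(s)$ vanishes at some zero of $f(s)$. Let $\varphi$ be the largest factor of $f(s)$ whose zeros are zeros of $r(s)$, and $\psi$ the analogous factor of $g$ on $C_q$. Both define the part of the cycle $f=g=0$ on which $r$ vanishes. So $(\dlog\varphi,-\dlog\psi)$ is a pair as above. It follows that $\varphi$ and $\psi$ are $f$ and $g$ up to constants, which is the last assertion.

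Finally, $B'$ and $B$ are normal, have integral fibres over the $f$-line, and have the same generic fibre. Comparing volume forms, we see that the map between the fibres over $\lambda\ne0$ is dominant. So $f-\lambda$ defines the same valuation for both, and $B'[1/f]=B[1/f]$.
\end{proof}

We always choose $r$ as in the lemma. Let $e_p$ be the degree of $r(s)$, taken to be zero if $r(s)=0$, and define $e_q$ likewise. Note that $\deg f(s)=m$. If $e_p>0$, then $r^m$ and $f^{e_p}$ appear in $p$, and the Newton polygon of $p$ lies in the triangle which they span with $1$.

We call $f$ {\it standard} if $B=\C[f,x,y,z]$ for a frame $(x,y,z)$ with $xz=F(f,y)\in\C[f,y]$.

\begin{lemm}\label{standard}
If a triple has $n=1$, then $f$ is standard, with $x=g$. If $f$ is standard, then $f$ is a coordinate of $\C[xz,y_0]$ for a coordinate system $(x,y_0,z)$. If moreover $m(f)\ge2$, then the pair $(\C[x],\C[z])$ is unique up to $G_f$.
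\end{lemm}
\begin{proof}
If $q=r-\psi(g)$, set $y:=f^*$. Then $\Delta(y)\in\C^*g$, and $y$ is a polynomial on $C_p$. The last argument of Lemma \ref{triple}, now valid for all $\lambda$, shows that $f$ is standard.

If $f$ is standard, then $(f,x,fy)$ is a triple, so $F=0$ is a polynomial curve. It is smooth because $X$ is. By the Abhyankar-Moh-Suzuki theorem \cite{AM}, $\C[f,y]=\C[F,y_0]$ for some $y_0$, and so $B=\C[x,y_0,z]$. For two such frames, the factor $c$ in (\ref{frames}) is a constant. Hence, after rescaling $y$ and translating it by an element of $\C[f]$, they satisfy the same relation.
\end{proof}

There are two moves on triples. A {\it shear} replaces $r$ by $cr+h(f,g)$, where $c\in\C^*$ and $h(0,0)=0$. If $m\ge2$ and $e_q>0$, the {\it mutation} replaces $g$ by $g^*$; symmetrically, we may replace $f$ by $f^*$. The result is a triple. Indeed, no $f-\lambda$ divides $g^*$, so $\C[f,g^*]$ is a kernel by Lemma \ref{comb}, and the volume form only changes sign. Since $gg^*=r^m$ on $C_q$, the mutation preserves $p$ and $e_q$, and replaces $n$ by
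$$n^*=me_q-n\ge1 .$$

We call a triple {\it coprime} if $m,n\ge2$ and $\gcd(m,n)=1$. By shears we can then {\it normalize} it, that is, make $e_p$ and $e_q$ as small as possible. This means that $m\nmid e_p$ and $n\nmid e_q$. Set
$$\beta_p:=\frac{m}{ne_p},\qquad \beta_q:=\frac{n}{me_q}.$$
For a normalized triple, neither number is $1/2$. We call a coprime triple {\it minimal at $f$} if $\beta_q<1/2$, that is, $n<n^*$, after normalization. Minimality at $g$ is defined by $\beta_p<1/2$. A triple which is minimal at both is {\it exceptional}.

\begin{lemm}\label{four}
Every coprime triple is minimal at $f$ or at $g$.
\end{lemm}
\begin{proof}
Since $\beta_p\beta_q=1/(e_pe_q)$, it suffices to show that $e_pe_q\ge4$. Normalize and mutate as long as $mn$ decreases. This never increases $e_p$ or $e_q$. If we reach an exceptional triple, then $e_pe_q>4$. Otherwise, some mutation of a coprime triple gives, say, $n^*=1$. Then $r(s)=f(s)y(s)$ with $y(s)$ non-constant, so $e_p\ge m+1$. Since $me_q>n\ge2$, we cannot have $m=2$ and $e_q=1$.
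\end{proof}

\begin{lemm}\label{rigid}
Let $(f,g,r)$ be minimal at $f$. Then each kernel containing $\C[f]$ and another Danielewski algebra comes from a coprime triple $(f,g_1,r_1)$ with $n_1\ge n$. Equality holds if and only if this triple is minimal at $f$. In that case, an automorphism fixing $f$ sends $\C[g]$ to $\C[g_1]$.
\end{lemm}
\begin{proof}
The surface $Y:=\Spec B'/fB'$ is the quotient of a plane by a cyclic group of order $m$, with $g=u^m$, $r=uv$ and $g^*=v^m$. Let $C\subset Y$ be the image of the surface $f=0$ of $X$. Along $C$, the degrees of $u$ and $v$ are proportional to $n$ and $n^*$, and neither of these divides the other. For such weights, the leading form of a coordinate of $\C[u,v]$ is a monomial. So its degree along $C$ is at least that of $v$, unless it is linear in $u$. A locally nilpotent derivation of $Y$ lifts to the plane, where its kernel is generated by a coordinate. Hence, no non-zero element of its kernel vanishes on $C$.

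It follows that every kernel $A\ni f$ lies in $B'$. To see this, multiply its derivation by a power of $f$ so that it preserves $B'$ and is non-zero on $Y$. If $b\in A\setminus B'$, then $f^jb\in B'\setminus fB'$ for some $j>0$. This element vanishes on $C$, a contradiction.

A kernel as in the lemma comes from a triple $(f-\lambda,g_1,r_1)$. We have $g_1,g_1^*\in B'$, and so $r_1\in B'$ by normality. Write $\dlog g_1\wedge dr_1=J\dlog g\wedge dr$, so that $J\in\C^*(f-\lambda)/f$. The Hamiltonian derivation of $r_1$ preserves $B'$, and sends $g_1$ to $\pm Jg_1$. Iterating it, we find that $J$ is a polynomial. Thus $\lambda=0$, and the new frame generates $B'$, as in Lemma \ref{triple}. Its reduction is a frame of $Y$. By (F2), we have $g_1=u_1^m$ on $Y$ for a coordinate $u_1$, and $n_1\equiv\pm n\pmod m$. By the first paragraph, $n_1\ge n$, with equality only if $u_1\in\C^*u$. If the new triple is minimal at $f$, then equality holds by symmetry.

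Assume that $n_1=n$. After rescalings and shears, the two frames agree on $Y$, and (\ref{frames}) holds with $(-1)^\epsilon c=1$. We claim that $p_1=p$. This is clear if $m=2$. Otherwise, pass to a discrete valuation ring over $\C[f]_{(f)}$ in which $p$ splits. An exchange inverts the divisor classes of the ideals $(g,r-t)$, where $p(t)=0$. For both frames, these classes restrict to the same element of order $m$ in the class group of $Y$. So $\epsilon$ is even, and the claim follows.

We thus get an automorphism of $B'$ which sends one frame to the other, and is the identity on $Y$. Since $ff^*=q$, the valuation of $B$ defined by $f$ is that of the blow-up of $C$. The automorphism preserves this valuation and $B[1/f]$, and hence preserves $B$.
\end{proof}

The following proposition is proved in Section \ref{noexc}.

\begin{pro}\label{exc}
There is no exceptional triple.
\end{pro}

The proofs of Proposition \ref{exc} and Theorem \ref{key} do not use Proposition \ref{parent}, which we now derive from them.

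\begin{proof}[Proof of Proposition \ref{parent}]
First, let $f$ be standard, and $(f,g,r)$ a triple with $m,n\ge2$. We show that it is coprime. Since $B\ne B'$ is integral over the algebra generated by the kernels containing $f$, one of these is not in $B'$. By the second paragraph of the previous proof, the first entry of some frame of $Y$ is constant on $C$. If $\gcd(m,n)>1$, then the moves keep $n\ge2$, so by (F2) this frame comes from a triple. This is impossible, because $g$ is non-constant on $C_q$ for every triple.

If $f$ occurs in a triple which is coprime or has $n=1$, then mutations show that $f$ is standard or has a triple minimal at $f$. Now use the connectedness of $\cG$, the list (a)--(c) and Lemma \ref{rigid}. By induction along paths from $\C[x_1]$, every Danielewski polynomial with $m(f)\ge2$ has one of these two properties, up to an additive constant. Moreover, every triple with $m,n\ge2$ is coprime.

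The uniqueness in (i), and (ii), follow from Lemmas \ref{standard} and \ref{rigid}. A coprime triple is minimal at exactly one of $f$ and $g$, by Lemma \ref{four} and Proposition \ref{exc}. This gives (iii) in case (c). It also shows that the product of $m(f)$ and the value of $m$ at a parent decreases as we pass to parents, which completes (i). In case (b), we have $B=\C[f,g,y,z]$ with $gz=F(f,y)$. The substitution $f\mapsto f+gh(g)$ extends to an automorphism fixing $g$ and $y$, which gives (iii).
\end{proof}

\section{Toric charts}

A {\it degree function} is a non-zero map $\delta:B\setminus\{0\}\to\R_{\ge0}$ such that $-\delta$ is a valuation over $\C$. The elements of degree zero form, with $0$, a factorially closed subalgebra $B_\delta$. We call $\delta$ {\it positive} if $B_\delta=\C$. All our valuations are Abhyankar. We say that $\delta$ is {\it monomial} in $t_1,t_2,t_3$ if their initial forms are algebraically independent. As the $t_i$ vary, the degree of $\omega/(\dlog t_1\wedge\dlog t_2\wedge\dlog t_3)$ takes its least value $a(\delta)$ exactly in this case. In particular, for a triple,
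\begin{equation}\label{mono}
a(\delta)\le\delta(r),\quad\text{with equality if and only if $\delta$ is monomial in $f,g,r$.}
\end{equation}

\begin{dfn}
Let $R$ be a finitely generated domain with rational singularities, effectively graded by $\Z^k$, with $R_0=\C$. Let $Q\subset\R^k$ be a full-dimensional rational polyhedral cone which is non-negative on the weights of $R$. A {\it cell} of rank $k$ is a family $(\delta_w)_{w\in Q\setminus\{0\}}$ of degree functions, with a linear isomorphism $\iota:R\to B$ which carries the $w$-degree to $\delta_w$ for all $w$, and induces a ring isomorphism $R\simeq\gr_{\delta_w}B$ for interior $w$. A {\it chart} is a cell of rank three. Then $R=\C[S]$ for a saturated semigroup $S$.
\end{dfn}

We use the following standard facts on Gr\"obner degenerations (cf.\ \cite{KM}).

(G1) Fix homogeneous generators of $R$ and a Gr\"obner basis of their relations. Any lifts of the generators to $B$ define a cell, whose cone is cut out by requiring that the lifted relations keep their initial forms. Every cell lies in one of this form. Only finitely many such cones occur around a given generic $\delta_w$, since only finitely many weights have bounded $w$-degree.

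(G2) A face of a cell which contains positive degree functions is a cell, as rational singularities deform. If a rank three valuation of $R$ refines the grading and has a finitely generated saturated semigroup, then the cell lies in a chart with this semigroup.

(G3) A direction $\xi$ pointing into $Q$ at a positive $\delta=\delta_w$ induces a filtration $d_\xi$ of $\gr_\delta B$, the derivative of $\delta_{w+t\xi}$ at $t=0$. Two segments in charts which start at $\delta$ and induce the same filtration coincide near $\delta$.

(G4) The leading term of a non-zero locally nilpotent derivation is a non-zero homogeneous locally nilpotent derivation, and kills the initial forms of the kernel. On $\C[S]$, the kernel of such a derivation is spanned by a facet of $S$.

\begin{lemm}\label{top}
The ring $R$ of a cell is Gorenstein and has finite class group. If $u_0$ is the weight of a generator of its canonical module, then $a(\delta_w)=\langle w,u_0\rangle$. For a chart, $R=\C[s_1,s_2,s_3]^\Gamma$ with $\Gamma\subset\mathit{SL}_3(\C)$ finite and diagonal. If $\ell_i$ is the order of the pointwise stabilizer of the $s_i$-axis, then $\ell_1,\ell_2,\ell_3$ are pairwise coprime, and $|\Gamma|=\ell_1\ell_2\ell_3$.
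\end{lemm}
\begin{proof}
Take an interior $w$ with value group $\Z$, and let $\mathcal R$ be the Rees algebra of $\delta_w$. We have $\mathcal R/(t)=R$ and $\mathcal R[1/t]=B[t^{\pm1}]$. So $\mathcal R$ is factorial with rational singularities, and hence Gorenstein. Its canonical module is generated by $t^{a(\delta_w)-1}dt\wedge\omega$. Taking the residue gives the formula, which extends to all $w$ by continuity.

The variety $Y=\Proj\mathcal R$ compactifies $X$ by the prime divisor $Z=\Proj R$. Since $H^1(\mathcal O_Y)=H^2(\mathcal O_Y)=0$, we have $b_2(Y)=1$. Since $H^3_c(X)=0$, we get $b_2(Z)=1$. The surface $Z$ has rational singularities and $H^1(\mathcal O_Z)=0$. So its class group has rank one, and that of $R$ is finite. For a chart, this gives the description by $\Gamma$.

The interior of the Milnor fibre of $t$ is diffeomorphic to $X$, so its boundary is a homology $5$-sphere. Compute the cohomology of this boundary by nearby cycles on the link $L=S^5/\Gamma$. The vanishing cycles lie in degree two, along the three coordinate circles. There they form local systems $V_i$, whose fibre is the root lattice $A_{\ell_i-1}$ and whose monodromy is a permutation. We get
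$$\textstyle\bigoplus_iH^1(S^1,V_i)\simeq H^4(L,\Z)\simeq H_1(L\setminus\text{circles},\Z)=\Gamma .$$
The $i$-th summand is finite only if the permutation is an $\ell_i$-cycle, and then it is $\Z/\ell_i$. A prime dividing two of the $\ell_i$ divides the third. This is impossible, as $\Gamma$ lies in a two-dimensional torus.
\end{proof}

We call $N:=|\Gamma|$ the {\it order} of the chart. We write elements of $S$ as exponents in $s_1,s_2,s_3$, and let $\rho_1,\rho_2,\rho_3$ be the dual basis. From now on, we identify proportional degree functions, and normalize $w$ by $a(\delta_w)=w_1+w_2+w_3=1$. Thus $Q$ is a polygon in the triangle with vertices $\rho_i$. {\it Side} $i$ is the line $w_i=0$.

For a cell of rank two, write $R=\bigoplus_uH^0(\PP^1,\fD(u))$, where $\fD=\sum\fD_P\cdot P$ is a polyhedral divisor (cf.\ \cite[Section 1]{AL}). Call $P$ {\it special} if $\fD_P$ is not a lattice translate of the tail cone. The ring $R$ is toric if and only if there are at most two special points. The invariant prime divisors correspond to the vertices of the $\fD_P$, and to the rays of the tail cone which miss $\deg\fD$ \cite{PS}. Since the class group is finite, one of the following holds.

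(A) There is exactly one such ray, and each $\fD_P$ has one vertex.

(B) There is no such ray, one coefficient $\fD_{P_1}$ has two vertices, and the others have one.

\begin{lemm}\label{balance}
Suppose that, for a cell of rank two, $u_0$ is a non-negative combination of weights of elements killed by non-zero homogeneous locally nilpotent derivations of $R$. Then the cell lies in a chart.
\end{lemm}
\begin{proof}
We may assume that there are at least three special points. We use Liendo's classification (cf.\ \cite[Section 1.4]{AL}). For a derivation of fibre type, the weights of the kernel are orthogonal to a ray which misses $\deg\fD$. A derivation of horizontal type selects, for all but two points $P$, an integral vertex of $\fD_P$. The weights of its kernel attain their minimum on $\fD_P$ at this vertex.

In case (A), there is no derivation of horizontal type. So $u_0$ is orthogonal to the ray, whereas it has value $1$ on the primitive generator. Thus we are in case (B), and all the derivations are horizontal. There are then exactly two special points besides $P_1$, and one vertex $v'$ of $\fD_{P_1}$ is integral. Suppose that the other vertex $v$ has denominator $j\ge2$. All the derivations select $v'$, so $\langle u_0,v-v'\rangle\ge0$. But the canonical generator has order zero along the divisors of $v$ and $v'$, which gives $\langle u_0,v-v'\rangle=1/j-1<0$. So both vertices are integral. The order at either of the other two special points then has a saturated semigroup, and (G2) applies.
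\end{proof}

\begin{lemm}\label{wall}
Let $F$ be an edge of a chart which is not in a side, and $R_F$ its ring. Then either the chart extends across $F$, or the following holds after renumbering. The edge lies in the line
$$w_3=\beta_3:=c/(c+d),\qquad\text{where}\quad c\ge2,\quad d\ge1,\quad c\ne d,\quad c\mid\ell_3,\quad \ell_1\ell_2\mid c+d ,$$
and it also lies in a chart of order $Nd/c$. The ring $R_F$ is toric of order $N/c$ if $d=1$, and is not toric if $d\ge2$.
\end{lemm}
\begin{proof}
The chart refines the grading of $R_F$ by the order at a point $P_0\in\PP^1$. So $S$ consists of the pairs $(u,j)$ with
$$\textstyle-\lfloor\fD_{P_0}(u)\rfloor\le j\le\sum_{P\ne P_0}\lfloor\fD_P(u)\rfloor .$$
Suppose that at most one point $P\ne P_0$ is special. A coordinate of $\PP^1$ with zero $P_0$ and pole $P$ gives an isomorphism $R_F\simeq\C[S]$. The corresponding generators differ from the old ones by terms which are lower on the interior of $Q$. By (G1), their lifts define a chart which contains $Q$ and extends across $F$.

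Suppose that two points $P\ne P_0$ are special. Since $S$ is saturated, the sum of the round-downs above is the round-down of the sum, whenever $u$ is deep in the weight cone. Hence, no two points $P\ne P_0$ carry non-integral vertices. So we are in case (B), and $\fD_{P_1}$ has integral vertices, say $0$ and $e$. There is exactly one more special point $P_2\ne P_0$. Let $v_2$ and $v_0$ be the vertices at $P_2$ and $P_0$, with denominators $c\ge2$ and $d$. Then
$$\rho_1=c(v_2,-1),\qquad\rho_2=c(v_2+e,-1),\qquad\rho_3=d(v_0,1),$$
and the last coordinate vanishes on $F$. Since $\ell_i$ is the lattice length of the segment opposite to $\rho_i$, we get the line and the divisibilities. Exchanging $P_0$ and $P_2$ gives the second chart, and a determinant gives its order. If $c=d$, then $\ell_1\ell_2\mid2$, so $s_3/(s_1s_2)$ is $\Gamma$-invariant. But its $c$-th power is the primitive character $(0,1)$, a contradiction.
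\end{proof}

In the second case, we call $F$ {\it wall} $3$. It is {\it descending} if $\beta_3>1/2$, that is, if the second chart has smaller order, and {\it ascending} otherwise. By Lemma \ref{wall} and (G1), every chart lies in a {\it complete} chart, one which is bounded only by sides and walls. Its polygon is given by $w_i\ge0$, and $w_i\le\beta_i$ for the walls. Note that
\begin{equation}\label{beta}
\beta_i=\ell_i/(k_i\ell_j\ell_l)\quad\text{for a positive integer $k_i$, where }\{i,j,l\}=\{1,2,3\}.
\end{equation}
So $1/(\beta_i\beta_j)$ is an integer. As $\beta_i\ne1/2$, it follows that $\beta_i+\beta_j\ne1$. Thus a complete chart which meets a side contains a segment of it.

For a coprime triple, write $f^ig^jr^l$ as $s_1^ls_2^{l+ni}s_3^{l+mj}$, and let $S$ be the semigroup of the non-negative exponents so obtained. The {\it region} of the triple is the set of monomial weights with
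$$\delta(r)=1,\qquad 0\le\delta(f)\le m/e_p,\qquad0\le\delta(g)\le n/e_q,$$
that is, $0\le w_2\le\beta_p$ and $0\le w_3\le\beta_q$. Its {\it corner} is the point where both upper bounds are attained. Expand $b\in B$ in $\C[f^{\pm1},g^{\pm1},r]$. By Lemma \ref{triple}, for $j>0$,
\begin{equation}\label{div}
\text{$p^j$ divides the coefficient of $g^{-j}$, and $q^j$ divides the coefficient of $f^{-j}$.}
\end{equation}
Hence, in the interior of the region, all initial forms of elements of $B$ lie in $\C[S]$.

\begin{lemm}\label{types}
Let $Q$ be a complete chart. On side $i$, away from the vertices, $B_\delta$ is a Danielewski algebra with $m=\ell_i$. We have $\rho_i\in Q$ if and only if $\ell_i=1$, and then $B_\delta$ is a kernel at $\rho_i$. After renumbering, $Q$ has one of the following types.
\begin{itemize}
\item[\rm I.] $\ell=(1,1,m)$. The three sides belong to $\C[z]$, $\C[x]$ and $\C[f]$ for a basic cycle. If $m\ge2$, the wall is descending. It lies in a complete chart of type {\rm I} and smaller order, whose first two sides belong to $\C[z]$ and $\C[x]$.
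\item[\rm II.] $\ell=(1,m,n)$ with $m,n\ge2$. The chart is the part $w_1\ge0$ of the region of a normalized coprime triple, and $(\beta_2,\beta_3)=(\beta_p,\beta_q)$.
\item[\rm III.] All $\ell_i\ge2$, and $w_1>1/2$ on $Q$.
\end{itemize}
\end{lemm}
\begin{proof}
On side $i$, we have $B_\delta=\C[f]$, where $f$ lifts the least invariant power of $s_i$. At a generic point of the side, the graded ring of $B\otimes\C(f)$ is $\C(f)[x,y,z]/(xz-y^{\ell_i})$. The lower terms of the lifted relation which involve $x$ or $z$ are removed by triangular changes of $x$ and $z$. So $m(f)=\ell_i$.

If $\ell_i=1$, then there is no wall $i$, and $\rho_i\in Q$. Conversely, let $\rho_i\in Q$ and $\delta=\delta_{\rho_i}$. Comparing Hilbert functions with $\C[S]$, we see that each graded piece for $\delta$ has rank one over $B_\delta$. So $B$ becomes a polynomial ring in one variable over the fraction field of $B_\delta$. Hence, $\delta$ is the degree function of a locally nilpotent derivation with kernel $B_\delta$. Now, the plane $\Spec B_\delta$ degenerates to the quotient of the plane $s_i=0$ by $\Gamma$. The link of this quotient is a lens space and a homology sphere, so it is $S^3$. Thus $\Gamma$ acts on the plane as a reflection group, and $\ell_i=1$.

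Type I is clear if $m=1$. Otherwise, $B$ is generated by lifts $x,z,y,f$ of $s_1^m,s_2^m,s_1s_2,s_3$, with one relation $xz=y^m+\cdots$. Since $Q$ contains $\rho_1$, $\rho_2$ and the adjacent parts of the sides, the only lower terms involving $x$ or $z$ are constant multiples of them. So we may write $xz=F(f,y)$, and Lemma \ref{standard} applies. On the wall, the initial form of the coordinate $F$ is $(y^c+\lambda f^d)^j$ with $c=1$ or $d=1$. If $c=1$ or $\lambda=0$, the graded ring is $\C[S]$, which is impossible on a wall. Hence $d=1$, and the graded ring is toric with $\ell=(1,1,j)$.

In type II, let $f,g,r$ lift $s_2^n,s_3^m,s_1s_2s_3$. Each $\delta_w$ is monomial in them, and $\C[f,g]$ is the kernel at $\rho_1$. Since $a(\delta_w)=\delta_w(r)$, the polynomial $\Delta(r)\in\C[f,g]$ has leading term $fg$, up to a constant. It is the plinth, because every monomial of $S$ of degree one in $s_1$ is divisible by $s_1s_2s_3$. Its lower terms are powers of $f$ or of $g$, and only one of the two can occur non-linearly. So, after changing $f$ and $g$ by lower terms, it is $fg+\lambda$. Lemma \ref{comb} gives $\lambda=0$, and we have a coprime triple. The leading exponents of $g^*$ and $f^*$ lie in $S$, so $Q$ lies in the region. The normalizing shears add terms of degree at most $\delta_w(r)$, and keep $\delta_w$ monomial. At a general point of a wall inside the region, the graded ring would be contained in $\C[S]$ and have the same Hilbert function. This contradicts Lemma \ref{wall}.

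In type III, assume that $\ell_1>\ell_2>\ell_3$. By (\ref{beta}), we have $w_2+w_3\le(\ell_2/\ell_3+\ell_3/\ell_2)/\ell_1$. If $\ell_3=2$, then $\ell_1\ge\ell_2+2$. If $\ell_3\ge3$, then $\ell_1\ge\ell_2+1\ge5$. In both cases the bound is less than $1/2$.
\end{proof}

\section{Families of degree functions}

In this section, we use the minimal model program to fill in finite subgraphs of $\cG$.

\begin{pro}\label{fill}
Let $\cG_1$ be a finite subgraph of $\cG$ containing a kernel. There exist a convex polytope $\Pi$ with a finite polyhedral subdivision, a continuous map $\gamma:\cG_1\to\Pi$, and non-empty sets $M(\mu)$ of degree functions for $\mu\in\Pi$, with the following properties.
\begin{itemize}
\item[\rm (1)] $M(\mu)$ is constant on each open polyhedron of the subdivision, and can only grow on passing to a face.
\item[\rm (2)] Each $M(\mu)$ is a convex subset of a chart, or else the algebras $B_\delta$, $\delta\in M(\mu)$, and their intersection are vertices of $\cG$.
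\item[\rm (3)] On the image of an edge $\C[f]\subset A$, all $\delta\in M(\mu)$ have $\delta(f)=0$. At the image of a kernel $A$, they have $B_\delta=A$.
\end{itemize}
\end{pro}

We use the following finite generation theorem of Liu-Xu-Zhuang \cite[Theorem 4.2]{LXZ} and Xu-Zhuang \cite{XZ}; see \cite[Section 1]{Ch} for the formulation by Rees algebras.

(FG) Let $(Y,E+\Theta)$ be a projective $\mathbb Q$-factorial dlt pair with $\lfloor E+\Theta\rfloor=E=E_1+\dots+E_k$. Suppose that $-(K_Y+E+\Theta)$ is ample and $\mathbb Q$-linearly equivalent to a positive combination of all the $E_j$. Consider the section ring of a sufficiently divisible multiple of this divisor. Its extended Rees algebra for $E_1,\dots,E_k$ is flat over $\C[t_1,\dots,t_k]$. The fibre over the origin is the graded ring of each monomial valuation with positive weights along $\bigcap E_j$. It is finitely generated and is a cone over a klt log Fano pair, so it has rational singularities.

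\begin{proof}[Proof of Proposition \ref{fill}]
Let $h_1,\dots,h_s$ consist of $x_1,x_2,x_3$ and non-constant generators of the vertices of $\cG_1$. Blow up $\PP^3$ at infinity to obtain a compactification $W$ of $X$, with simple normal crossing boundary $D$, on which each $h_i$ is a morphism to $\PP^1$. Let $H_i$ be the polar divisor of $h_i$, and $H_0$ an effective ample divisor with support $D$. For $\lambda\in\R_{\ge0}^{s+1}$, set
$$\textstyle L_\lambda:=\mathrm{div}\,\omega+D+\sum_{i=0}^s\lambda_iH_i .$$
The components of $D$ are a basis of $\mathrm{Pic}\,W$. Hence, if $\delta=-v$ is a degree function, then $v(L)\ge0$ for each pseudo-effective $L$ supported on $D$. We have $v(H_i)=\delta(h_i)$ for $i\ge1$. Also $v(\mathrm{div}\,\omega+D)\le-a(\delta)$, with equality if $v$ is a monomial valuation of $(W,D)$.

For $\mu\in\R^{s+1}_{\ge0}$ with $\mu_1,\mu_2,\mu_3>0$, let $\lambda(\mu)$ be the least multiple of $\mu$ for which $L_\lambda$ is pseudo-effective. Let $M(\mu)$ be the set of degree functions $-v$, with $v$ a monomial valuation of $(W,D)$, such that $v(L_{\lambda(\mu)})=0$. By the geography of threefold log models \cite{SC}, the $\lambda$ in a bounded box with $L_\lambda$ pseudo-effective form a rational polytope. The set $M(\mu)$ depends only on the least face containing $\lambda(\mu)$. This gives (1) on each rational polytope of vectors $\mu$.

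\medskip\noindent{\it Step 1. Choice of $\Pi$.}
If $L_\lambda$ is pseudo-effective, then so is $L_\lambda+(7-\lambda_i)H_i$ for $i\ge1$. Indeed, it is nef on a minimal model over $\PP^1$, since extremal rays have length at most $6$. So $\lambda_i(\mu)>7$ implies that $\delta(h_i)=0$ on $M(\mu)$.

Send a vertex $V$ of $\cG_1$ to $e_1+e_2+e_3+\kappa\sum_{h_i\in V}e_i$, where the $e_i$ are the unit vectors, and extend linearly over the edges. At a kernel $A$, and along an edge $\C[f]\subset A$, the degree function of the derivation of $A$ bounds the ratio of $\lambda(\mu)$ to $\mu$ from below, independently of $\kappa$. So (3) holds for a large integer $\kappa$.

Let $\Pi$ be the convex hull of the image, translated by $\varepsilon e_0$, and translate $\gamma$ as well. For small rational $\varepsilon>0$, property (1) shows that (3) persists. It also shows that each $M(\mu)$, $\mu\in\Pi$, lies in some $M(\mu')$ with $\mu'_0=0$. Thus there are $\lambda'_i\ge0$ such that
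\begin{equation}\label{bal}
\textstyle a(\delta)=\sum_{i\ge1}\lambda'_i\delta(h_i)\quad\text{for all }\delta\in M(\mu).
\end{equation}
In what follows, we may take $\mu\in\Pi$ rational. Write $L:=L_{\lambda(\mu)}=K_W+D+H$, with $H$ ample. We use the minimal model program of \cite{BCHM}, and the fact that the dual complex of a dlt log Fano pair is a simplex (cf.\ \cite{KX}).

\medskip\noindent{\it Step 2. The set $M(\mu)$ is not empty.}
The program for $K_W+D$ with scaling of $H$ ends with a Mori fibre space, and $L$ is numerically trivial on its general fibre $F$. The components $E_1,\dots,E_k$ of the boundary of $F$ are numerically proportional, say in the ratio $w_1:\dots:w_k$, and are ample. They meet in an irreducible stratum of codimension $k$, at whose generic point the program is an isomorphism. Let $v$ be the monomial valuation with weights $w_j$. Then $v(L)=0$.

Suitable multiples of the $E_j$ are linearly equivalent, and define a rational map $F\dashrightarrow\PP^{k-1}$. The weighted blow-up which extracts $v$ resolves it. The general fibres are projective of positive dimension, and their components meet the boundary exactly along the divisor of $v$. So an element $b\in B$ with $v(b)>0$ vanishes on these fibres, and is zero. Hence $-v\in M(\mu)$.

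\medskip\noindent{\it Step 3. The shape of $M(\mu)$.}
By non-vanishing, $jL+\mathrm{div}\,\varphi\ge0$ for some $j>0$ and $0\ne\varphi\in B$. Then $\delta(\varphi)=0$ on $M(\mu)$.

Suppose that some such $\varphi$ is not constant. Take $\delta\in M(\mu)$. If $B_\delta$ has transcendence degree one, it is the algebraic closure of $\C[\varphi]$ in $B$. If it has transcendence degree two, it is a kernel. Indeed, the generic curve over $B_\delta$ has $\delta$ as its only place at infinity, since $\delta\ge0$. The relative form of $\omega$ has no zero, and has a pole of order at least two there, since $a(\delta)=v(H)>0$. So the curve is an affine line. It follows that the second alternative of (2) holds as soon as one of the $B_\delta$ is a vertex of $\cG$.

Suppose that every such $\varphi$ is constant. Then $L\ge0$ has Iitaka dimension zero. Let $Y$ be a good minimal model of $L$, obtained by scaling with $H$. It is isomorphic to $W$ outside the support of $L$, and the contracted divisors are exactly the components of $L$. Let $E=E_1+\dots+E_k$ be the image of $D$. The image of $H$ is nef, so there is an ample $\mathbb Q$-divisor $P$ on $Y$ which is a positive combination of the $E_j$. For small $\eta>0$, take a general effective $\mathbb Q$-divisor equivalent to $H-\eta P$ on $W$, and let $\Theta$ be its image. The steps of the program stay negative under this perturbation. So $(Y,E+\Theta)$ is dlt, and $-(K_Y+E+\Theta)\sim_{\mathbb Q}\eta P$.

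The valuations in $M(\mu)$ are monomial along the simplex of $E$. Apply (FG), and invert the section $1$, which turns the section ring into $B[t^{\pm1}]$. We find that $M(\mu)$ is a cell of rank $k$, whose cone is dual to the effective cone of $Y$. If $k=3$, it is a chart. If $k=2$, it lies in a chart by (\ref{bal}), (G4) and Lemma \ref{balance}, since each $h_i$ lies in a kernel. If $k=1$, it is a single positive degree function.

Finally, move through $\Pi$ from the image of a kernel. Consecutive sets $M(\mu)$ are nested and non-empty. By induction and Lemma \ref{types}, each of them contains a $\delta$ which is positive and lies in a chart, or has $B_\delta\in\cG$. This proves (2).
\end{proof}

\section{Proof of Proposition \ref{exc}}\label{noexc}

Suppose that an exceptional triple exists, and let $\cG_0$ be its component in $\cG$. Start from its two Danielewski algebras. Take translates under $G$, and add $\C[f]$ whenever some triple $(f,g,r)$ is minimal at $f$ and $\C[g]$ is already present. Each algebra $\C[f]$ so obtained has such a triple. By Lemmas \ref{four} and \ref{rigid}, every Danielewski algebra sharing a kernel with it is also obtained. Hence, $\cG_0$ contains no coordinate, and all triples in $\cG_0$ are coprime.

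\begin{lemm}\label{num}
For a triple in $\cG_0$, every monomial of $S$ of the form $s_1^l$, $s_1^ls_2$ or $s_1^ls_3$ with $l>0$ has degree greater than $1$ on the region. In particular, $w_1>0$ on the region.
\end{lemm}
\begin{proof}
Such a monomial is $r^{\max(ni,mj)}f^{-i}g^{-j}$, with $i,j\ge1$ and $|ni-mj|\le1$. Its degree is least at the corner, where it is
$$|ni-mj|/2+i(n/2-m/e_p)+j(m/2-n/e_q).$$
Normalizing does not increase this number. The mutation $n\mapsto me_q-n$ preserves it, and preserves the conditions on $(i,j)$, if we replace $j$ by $e_qi-j$. So we may assume that the triple is normalized and exceptional. At the corner, $w_1=1-\beta_p-\beta_q>1/2-2/(e_pe_q)$.

For $s_1^l$, we have $mn\mid l$. If $e_pe_q\ge6$, then $w_1>1/6$ and $mn\ge6$. Otherwise, say $(e_p,e_q)=(1,5)$. Then $w_1>1/10$ and $2m<n<5m/2$, so $mn\ge21$.

For $s_1^{l+1}s_3$, the integer $l$ is a positive multiple of $m$, and $n\mid l+1$. If the degree is at most $1$, then $\beta_p\ge lw_1>l(1/2-\beta_p)$. This gives $2m<ne_p<2m+2m/l$. Hence $l=m$ and $ne_p=2m+1$, so $n$ divides both $m+1$ and $2m+1$. This is impossible. The remaining case is symmetric.
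\end{proof}

\begin{lemm}\label{small}
Let a degree function $\delta$ be monomial in a triple $(f,g,r)$ of $\cG_0$, with $\delta(r)=1$.

{\rm (i)} If $\delta$ is not positive, then $B_\delta\in\cG_0$.

{\rm (ii)} Let $\delta$ be positive. If $b\in B$ lies in no kernel and $\delta(b)\le1$, then $b$ is, up to an additive constant, the third entry of a triple in $\cG_0$.
\end{lemm}
\begin{proof}
By mutating in both directions, we get triples $(f_j,f_{j+1},r)$ for $j\in\Z$, with $f_0=f$ and $f_1=g$. By (\ref{mono}), $\delta$ is monomial in each. Put $e_j:=e_p$ for even $j$ and $e_j:=e_q$ for odd $j$, and set $t_j:=\delta(f_j)-m(f_j)/e_j$. Then
$$t_{j-1}+t_{j+1}=e_j\max(t_j,0).$$
If some $t_j\le0$, then two consecutive terms are non-positive, so $\delta$ lies in the region of one of these triples.

Suppose that all $t_j>0$, and let $\delta_0$ be the corner for $(f,g,r)$. We show that $\delta\ge\delta_0$, by a Newton polygon argument familiar from rank two cluster algebras (cf.\ \cite{LLZ}). The number $t_{j-1}t_{j+2}-t_jt_{j+1}$ does not depend on $j$. If it were negative, the ratios $t_{j+1}/t_{j-1}$ would strictly decrease. Then $t_j$ would tend to zero in one direction, and the number would be zero. Hence $t_{-1}t_2\ge t_0t_1$.

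Let $-u$ and $-v$ be the least exponents of $f$ and $g$ in the $\delta_0$-initial form of an element of $B$. We need a term $f^ig^jr^l$ of this form with $it_0+jt_1\ge0$. This is clear if $u,v\le0$. By (\ref{div}), some term gives at least $vt_{-1}-ut_0$ if $v>0$, and some term gives at least $ut_2-vt_1$ if $u>0$. One of the available bounds is non-negative, as $t_{-1}t_2\ge t_0t_1$. So $\delta\ge\delta_0$.

Thus, for both assertions, we may assume that $\delta$ lies in the region. There, leading exponents lie in $S$ and $w_1>0$. So $B_\delta$ is $\C$, $\C[f]$, $\C[g]$ or $\C[f,g]$, which proves (i).

For (ii), choose a triple in $\cG_0$, and a positive $\delta$ in its region with $\delta(b)\le\delta(r)$, so that $mn$ is least. Suppose that $w_3>1/2$, and move $w$ towards $\rho_3$ until $w_3=\beta_q$. The inequality $\delta(b)\le\delta(r)$ persists. For where it first failed, an exponent in $S$ of degree $1$ would involve $s_3$ at least twice. The end point lies in the region of the mutated triple, and $n^*<n$. This is a contradiction. Hence $w_3\le1/2$, and likewise $w_2\le1/2$.

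By Lemma \ref{num}, the monomials of $S$ of degree at most $1$ are now $r$ and monomials in $f$ and $g$, with at most one exception. Up to symmetry, the exception is $s_1^2s_2^2$, and occurs when $m=2$ and $w_3=1/2$. It is the leading term of $g^*$. Subtracting leading terms, we get $b=c_0g^*+c_1r+h(f,g)$.

If $c_0\ne0$, then $\delta(g)=1$, so $h\in c_2g+\C[f]$. The shear $r\mapsto r+tg$ changes $c_2$ to $c_0t^2-c_1t+c_2$. We choose $t$ so that this vanishes, and mutate. So we may assume that $c_0=0$. Then $c_1\ne0$, because $b$ lies in no kernel, and (ii) follows.
\end{proof}

Call a degree function {\it bad} if it is as in Lemma \ref{small}, or if $B_\delta\in\cG_0$. We claim that, if a complete chart contains a bad $\delta$, then all its members are bad.

First, let $\delta$ be positive. The lift $b$ of $s_1s_2s_3$ lies in no kernel by (G4), and $\delta_w(b)=a(\delta_w)$ on the chart. By Lemma \ref{small} (ii) and (\ref{mono}), every $\delta_w$ is bad.

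Next, let $\delta$ lie on side $i$. Then $B_\delta\in\cG_0$, so $\ell_i\ge2$. We use induction on the order. Type I cannot occur, since $\cG_0$ contains no coordinate. In type II, the triple of the chart is in $\cG_0$. In type III, we have $i\ne1$, so the descending wall $1$ meets side $i$. It lies in a complete chart of smaller order, and so is bad by induction. It contains positive points, and the first case applies. This proves the claim.

Now apply Proposition \ref{fill} to the two vertices $\C[x_1,x_3]$ and a kernel in $\cG_0$. By the claim and Lemma \ref{small} (i), a set $M(\mu)$ with one bad member has only bad members. Since $\Pi$ is connected, we get $\C[x_1,x_3]\in\cG_0$. This is a contradiction, and Proposition \ref{exc} is proved. \qed

\section{Proof of Theorem \ref{key}}

We retract the charts onto $\cG$, one order at a time. A complete chart is {\it reduced} at a positive point $\delta$ if $\delta$ is not on a descending wall. By crossing descending walls, we can pass from any chart containing $\delta$ to a reduced one. For a reduced chart, we define its {\it ray} at $\delta$ as follows.

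In type I, the ray runs away from the {\it centre} $o=(1/3,1/3,1/3)$. It is not defined at the centre.

In type II, exactly one wall is ascending, by Lemma \ref{four} and Proposition \ref{exc}. Say it is wall $2$. The ray runs away from $o=(1/4,1/2,1/4)$, which lies beyond this wall.

In type III, the ray runs towards $\rho_1$.

In each case, the ray ends on a side or on a descending wall.

\begin{lemm}\label{ray}
Two complete charts $Q$ and $Q'$ which are reduced at $\delta$ have the same order. Either both have $\delta$ as their centre, or they have the same ray at $\delta$.
\end{lemm}
\begin{proof}
Set $R:=\gr_\delta B$. Once the orders are known to agree, it suffices to show that the rays agree near $\delta$, since the argument applies again at each later point.

Suppose that $Q$ has type III. As in the proof of Lemma \ref{types}, the filtration $d_{\rho_1}$ is the degree function of a locally nilpotent derivation of $R$. Let $A$ be its kernel. The dimensions of $R$ and $A$ up to degree $t$ grow like $\nu t^3/6$ and $\nu w_1t^2/2$, where $\nu=1/(Nw_1w_2w_3)$. By (G4), the leading exponents of $A$ for $Q'$ lie in a facet, say the $j$-th. Comparing growth, we get $w'_j\ge w_1>1/2$. This determines $j$. Since $Q'$ is reduced, $\rho_j$ points into $Q'$. So we may compute leading exponents for an order which refines $d'_{\rho_j}$. It follows that $A$ lies in the degree zero part of $d'_{\rho_j}$. Both algebras are kernels of locally nilpotent derivations, so they are equal, and $d_{\rho_1}=d'_{\rho_j}$. By (G3), the two segments agree near $\delta$. They enter the interiors of the charts, so $\C[S]\simeq\C[S']$, and we are done.

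Now let both charts have type I or II. Then $\delta$ is an interior point, or lies in the interior of an ascending wall. Accordingly, $R$ is toric or not. In either case, the chart gives a maximal torus of the linear algebraic group of graded automorphisms of $R$. This torus determines the toric degeneration: on a wall, $P_0$ is the special point with the larger denominator. Maximal tori are conjugate under the identity component. Hence $Q$ and $Q'$ have the same $S$ and $w$, and their filtrations $d_\xi$ are conjugate under this component.

Consider a derivation of $R$ of degree zero. Its leading term on $\C[S]$, for an order refining $\xi$, is diagonal or is a {\it root} $s^u\,\partial/\partial s_j$. Here $s^u$ is a monomial of degree $w_j$ in the other two variables. So the two filtrations $d_\xi$ are equal, provided that no root of $w$-degree zero has positive $\xi$-degree.

In type I, every such root has non-negative $o$-degree, so $\xi=w-o$ satisfies the condition.

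In type II, $\Gamma$-invariance forces $s^u$ to involve both of the other variables, or to be $s_1^l$ with $l\ge2$. Thus $s^u$ has $o$-degree at least $1/2$, and $\xi=w-o$ again satisfies the condition. It remains to check that the same wall is ascending in $Q$ and $Q'$. If $w_1\ge1/2$, then $\xi=\rho_1$ satisfies the condition all the way to the vertex. So the two charts have the same kernel, and the same $\beta_p$ and $\beta_q$. Otherwise, by symmetry, let $w_1,w_2<1/2$. Then $\xi=\rho_3$ satisfies the condition all the way to wall $3$, so the charts have the same $\beta_3$.
\end{proof}

Let $\cT$ be a local system of sets on $\cG$, possibly with empty fibres, whose monodromy along each basic cycle is trivial. Let $\cV_0$ be the union of the sides of all complete charts, and $\cV_N$ the union of $\cV_0$ and the charts of order at most $N$. A {\it path} in $\cV_N$ is a finite sequence of segments, each lying in a side or in such a chart. On $\cV_0$, we set $\cT(\delta):=\cT(B_\delta)$, and we have transport along paths.

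\begin{lemm}\label{extend}
The sets $\cT(\delta)$ and the transport along paths extend to all $\cV_N$, so that the transport along each loop within a chart is trivial.
\end{lemm}
\begin{proof}
Assume that this is done for $\cV_{N-1}$. By Lemma \ref{ray}, a complete chart of order $N$ meets $\cV_{N-1}$ exactly in its sides and descending walls. For any other point $\delta$, except a centre, let $\cT(\delta)$ be the fibre at the end of its ray. Define the transport along a segment which avoids the centre by projecting it along the rays. By Lemma \ref{ray}, these definitions do not depend on the chart. They extend the old ones, since the projection fixes the descending walls and the sides; in type III it moves points along a side, which does not change $B_\delta$. In types II and III, the chart projects onto an arc, so loops have trivial transport.

In type I, we check that the transport around the boundary is trivial. If $N=1$, the boundary is a basic cycle. Otherwise, use the chart of smaller order in Lemma \ref{types}, and let $\C[f']$ belong to its third side. By induction, the transport along the wall is that from $\C[x]$ to $\C[z]$ through $\C[f']$. By two basic cycles, it equals the transport through $\C[x,z]$, and hence that through $\C[f]$.

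It remains to treat a centre $\delta$. The identity component of the graded automorphism group of $\gr_\delta B$ is the image of the centralizer of $\Gamma$ in $\mathit{GL}_3(\C)$, so it is reductive. The initial directions at $\delta$, in all charts of order $N$, form its spherical building, taken modulo the grading torus. This is a connected graph whose cycles are generated by the apartments. By (G3) and Lemma \ref{ray}, each direction determines an end point in $\cV_{N-1}$, and each apartment is sent to the boundary of a chart of type I. So the pull-back of $\cT$ to the building is constant. We define $\cT(\delta)$ to be its set of sections.
\end{proof}

Finally, apply Proposition \ref{fill} to a finite subgraph $\cG_1$. The fibres of $\cT$ at the members of $M(\mu)$ are canonically identified, by transport in a chart or through the vertex $\bigcap B_\delta$. These identifications are compatible with the inclusions in (1). Indeed, when the larger set is a cell, the smaller one is a face of it, being cut out by a linear condition. So we get a local system on $\Pi$, which is constant because $\Pi$ is convex. By (3), its pull-back under $\gamma$ is the restriction of $\cT$ to $\cG_1$. Hence $\cT$ is constant on $\cG$.

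Take for $\cT$ a point over one component and the empty set over the others. We find that $\cG$ is connected. Then take the covering which corresponds to the normal subgroup generated by the basic cycles. We find that this subgroup is $\pi_1(\cG)$. Theorem \ref{key} follows. \qed

\end{document}
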